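\documentclass[11pt, a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\def\Z{\mathbb Z}
\def\G{\Gamma}
\def\e{\varepsilon}
\def\wh{\widehat}

\begin{document}

\title{The isomorphism problem for biautomatic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The isomorphism problem for biautomatic groups is unsolvable. It remains so for biautomatic groups with a finite $2$-dimensional classifying space. The groups that we construct are cycles of direct products of free groups. Each one records a pair of immersions of a finite graph, and such pairs can simulate reversible counter machines.
\end{abstract}
\maketitle

\section{Introduction}

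Biautomatic groups were designed for computation, and two of Dehn's three decision problems were solved for them at the outset: the word problem by Epstein \emph{et al.} \cite{E} and the conjugacy problem by Gersten and Short \cite{GS}. The third, the isomorphism problem, is recorded as open in Bridson's study \cite{B} of undecidability among the subgroups of biautomatic groups. For the wider class of automatic groups, its unsolvability was conjectured in \cite{E}; see \cite{Rees}. Our purpose here is to settle the problem for biautomatic groups.

\begin{thmA}\label{t:A}
There is a recursive sequence of pairs of finite presentations, defining groups $(G_i,G_i')$, such that
\begin{enumerate}
\item each $G_i$ and each $G_i'$ is biautomatic and has a finite $2$-dimensional classifying space;
\item the set $\{i\mid G_i\cong G_i'\}$ is not recursive.
\end{enumerate}
\end{thmA}

Supplying biautomatic structures as part of the input makes no difference, because such structures can be found from the presentations by exhaustive search (cf.~\cite[Chapter 5]{E}).

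Theorem \ref{t:A} contrasts with the solution of the isomorphism problem for hyperbolic groups, by Sela \cite{Sela} and Dahmani and Guirardel \cite{DG}, and for their central extensions, by Bridson and Reeves \cite{BR}. The closest negative results in the literature concern finitely presented subgroups of biautomatic groups (Baumslag, Bridson, Miller and Short \cite{BBMS}), combable groups (Bridson \cite{Bcomb}), and groups with quadratic Dehn function (Olshanskii and Sapir \cite{OS}). Each of those classes contains groups with an unsolvable conjugacy problem. We have to hide a computation where the conjugacy problem cannot see it.

To do so, we tie free groups together by commutation. For a free group $F$, let
$$
B(F)=(F\times F)\ast_\Delta(F\times F),
$$
where the amalgamation identifies the two diagonal subgroups. Write $F^-$ and $F^+$ for the two copies of $F\times 1$. Let $\mu,\nu:D\to F$ be monomorphisms between non-abelian free groups of finite rank, and let $n\ge2$. Arrange $B(F)$ and $n$ copies $B(D_1),\dots,B(D_n)$ of $B(D)$ in a cycle. Identify $D_i^+$ with $D_{i+1}^-$ by the identity map, embed $D_1^-$ in $F^+$ by $\mu$, and embed $D_n^+$ in $F^-$ by $\nu$. We write $G_n(\mu,\nu)$ for the fundamental group of this graph of groups.

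By an \emph{immersion} of graphs we mean a locally injective map that takes vertices to vertices and edges to non-trivial edge-paths. We use the same symbol for an immersion and for the monomorphism that it induces on fundamental groups.

\begin{thmA}\label{t:B}
There is an integer $n_0$ with the following property. Let $\mu,\nu:\G\to R$ be immersions of a finite connected graph of rank at least $2$ into a finite rose, taking edges to paths of length at most $M$. If $n>n_0M$, then $G_n(\mu,\nu)$ is biautomatic and has a finite $2$-dimensional classifying space.
\end{thmA}

Two pairs of monomorphisms $(\mu,\nu)$ and $(\mu',\nu')$ are \emph{equivalent} if there are isomorphisms $\psi,\phi$ with $\mu\psi=\phi\mu'$ and $\nu\psi=\phi\nu'$. Non-trivial elements of a free group are \emph{commensurable} if they have conjugate non-trivial powers. Let $r(\mu,\nu)$ be the rank of the subgroup of $H_1(D,\Z)$ generated by those $d\ne 1$ for which $\mu(d)$ and $\nu(d)$ are commensurable. We shall see that $r(\mu,\nu)$ can be recovered from the abstract group $G_n(\mu,\nu)$. The seed of undecidability is then provided by the following result.

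\begin{thmA}\label{t:C}
There is a recursive sequence of immersions $\mu_i,\nu_i:\G_i\to R_i$ and $\mu'_i,\nu'_i:\G'_i\to R_i$, of the kind in Theorem \ref{t:B}, and a non-recursive set $\mathcal H$, such that
\begin{enumerate}
\item if $i\in\mathcal H$ then $(\mu_i,\nu_i)$ is equivalent to $(\mu_i',\nu_i')$;
\item if $i\notin\mathcal H$ then $r(\mu_i,\nu_i)<r(\mu_i',\nu_i')$.
\end{enumerate}
\end{thmA}

Encoding a machine by a pair of morphisms goes back to Post, and the use of reversible machines to keep the morphisms injective goes back to Lecerf \cite{Lec} and Ruohonen \cite{Ruo}. We also borrow Bennett's device of undoing a computation once it has halted \cite{Ben}.

Most of our effort goes into Theorem \ref{t:B}. The difficulty is that $\nu\mu^{-1}$ does not preserve length. When one end of a path is moved, the disturbance that travels along the path is liable to be amplified each time the path goes round the cycle. We counter this by refracting paths at the edge spaces, following a law that damps disturbances coming from either end. This is reminiscent of the limited crossover condition of Hermiller, Holt, Rees and Susse \cite{HHRS}, which concerns disturbances from one end only.

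Section \ref{s:prelim} contains background. In Section \ref{s:C} we prove Theorem \ref{t:C} and deduce Theorem \ref{t:A} from Theorem \ref{t:B}, which is proved in Section \ref{s:B}.

\section{Preliminaries}\label{s:prelim}

We use Bass--Serre theory and the elementary closure properties of regular languages without comment.

\subsection{Biautomatic groups}
A group is \emph{biautomatic} if its elements are represented bijectively by a regular language, over a finite generating set, whose paths in the Cayley graph fellow-travel synchronously whenever their initial points and their terminal points are close. The alphabet may contain repeated generators and letters representing $1$. We use the following standard reformulation; compare \'Swi\k{a}tkowski's regular path systems \cite{Sw}.

Let $G$ act freely, properly and cocompactly by isometries on a proper geodesic space. Fix a subset $P$ that is a finite union of orbits, a point $v_0\in P$ and a constant $K$. A \emph{step} is an ordered pair of points of $P$ at distance at most $K$. There are finitely many orbits of steps, and we regard them as letters.

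\begin{lemma}\label{l:criterion}
Suppose that each pair $u,v\in Gv_0$ is joined by a sequence of steps $\sigma_{uv}$, chosen equivariantly. If the words spelt by these sequences form a regular language, and there is a constant $C$ such that
$$
d(\sigma_{uv}(t),\sigma_{u'v'}(t))\le C\,\big(d(u,u')+d(v,v')+1\big)
$$
for all $u,v,u',v'$ and $t$, then $G$ is biautomatic. (Paths are stationary once they have ended.)
\end{lemma}

\begin{proof}
Choose orbit representatives in $P$, including $v_0$, and let $g_p$ be the element that carries one of them to $p$. Evaluate the letter of a step $(p,p')$ as $g_p^{-1}g_{p'}$. Then $\sigma_{v_0,gv_0}$ spells a word for $g$, and the fellow-traveller condition passes to the Cayley graph because $p\mapsto g_p$ is a quasi-isometry.
\end{proof}

\subsection{Arrows on trees}\label{s:arrows}
A non-empty subtree $S$ of a simplicial tree $W$ puts an \emph{arrow} on each edge outside $S$, pointing towards $S$. Given subtrees $S_0,S_1,S_2,S_3$, of which $S_0$ is a vertex, we say that the arrows of $S_k$ have \emph{level} $k$, and we orient each edge by its arrow of highest level. We shall need three elementary observations.
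\begin{enumerate}
\item[(T1)] In this orientation every edge points towards the vertex $\pi_3\pi_2\pi_1(S_0)$, where $\pi_k$ is nearest-point projection to $S_k$. We call this vertex the \emph{sink}.
\item[(T2)] Suppose that a tree is oriented so that at most one edge leaves each vertex. Then either all edges point towards a unique sink, or there is an infinite directed ray.
\item[(T3)] If two subtrees are at Hausdorff distance at most $c$, then along any geodesic the edges on which their arrows differ have total length at most $2c$.
\end{enumerate}

\subsection{Reversible counter machines}\label{s:machines}
A counter machine has finitely many states and finitely many counters. Each instruction changes the state, and may also increment a counter, decrement a positive counter, or require a counter to be zero or positive. The machine is \emph{deterministic and reversible} if distinct instructions, viewed as partial maps of configurations, have disjoint domains and disjoint ranges.

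\begin{theorem}[Morita \cite{Mor}]\label{t:morita}
Every Turing machine can be simulated effectively by a deterministic reversible counter machine. In particular, it is undecidable whether such a machine halts from a given configuration.
\end{theorem}

We may assume that the initial configuration has no predecessor: add a counter that starts at zero and is incremented after every instruction.

We store the counters as the exponents of distinct primes in a positive integer $m$. Let $N$ be the product of these primes. Each instruction $\iota$ then multiplies $m$ by a fixed positive rational $\alpha_\iota$. Its domain is specified by a state and a set of residues mod $N$, and so is its range.

\section{Proof of Theorems \ref{t:C} and \ref{t:A}}\label{s:C}

\subsection{Proof of Theorem \ref{t:C}}
Fix a machine as in Section \ref{s:machines}, with initial configuration $(s_0,m_0)$. We shall build graphs whose edges are labelled $u|v$, meaning that $\mu$ sends the edge to the word $u$ and $\nu$ sends it to $v$. The rose has one petal for each letter that we use.

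A \emph{station with multiplier $p/q$} has three parts: two directed $N$-cycles, with vertex set $\Z/N$ and edges labelled $a|a$, and a loop labelled $a^q|a^p$. An edge labelled $b|b$ leads from vertex $0$ of the first cycle to the vertex of the loop, and another leads from there to vertex $0$ of the second cycle. \emph{Entrance $j$} is vertex $-j$ of the first cycle, and \emph{exit $j$} is vertex $j$ of the second.

Take a station with multiplier $1$ for each state, and one with multiplier $\alpha_\iota$ for each instruction $\iota$. If $(s,j)$ is in the domain of $\iota$, join exit $j$ of $s$ to entrance $j$ of $\iota$. If $(s,j)$ is in the range of $\iota$, join exit $j$ of $\iota$ to entrance $j$ of $s$.

Next, for each of these stations $x$, add a mirror station $\bar x$ with the reciprocal multiplier. Whenever exit $j$ of $x$ was joined to entrance $j$ of $y$, join exit $j$ of $\bar y$ to entrance $j$ of $\bar x$. If exit $j$ of a state $s$ is unused, join it to entrance $j$ of $\bar s$. All of the joining edges are labelled $b|b$. Since the machine is deterministic and reversible, no entrance or exit is used twice.

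Let $v_0$ be entrance $m_0$ of $s_0$, and let $v_1$ be exit $m_0$ of $\bar s_0$. Both are unused. Add an edge labelled $ba^{m_0}c\,|\,c$ from $v_1$ to a new vertex $v_2$, which will be the basepoint. If necessary, make the graph connected by adding edges labelled $z|z$, with a new letter $z$ for each. Call the result $\G_0$.

Put $w=a^{m_0}b$ and let $t$ be a new letter. Form $\G$ from $\G_0$ by adding an edge $e$ from $v_2$ to $v_0$ labelled $t\,|\,tw$. Form $\G'$ from $\G_0$ by adding a loop $e'$ at $v_2$ labelled $t|t$. On each side of the labels, the edges leaving a vertex have distinct first letters and the edges entering it have distinct last letters. So the labels define immersions $\mu,\nu$ of $\G$ and $\mu',\nu'$ of $\G'$.

The computation traces a directed path in $\G_0$ from $v_0$, which we call the \emph{run}. The run arrives at a station with multiplier $p/q$ carrying an integer $m$, at entrance $m$. It crosses $m$ edges of the first cycle, goes $m/q$ times round the loop, crosses $pm/q$ edges of the second cycle, and leaves carrying $pm/q$. If we cut the run after each $b$-edge, the pieces are labelled
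$$
a^{m_0}b\,|\,a^{m_1}b,\qquad a^{m_1}b\,|\,a^{m_2}b,\qquad a^{m_2}b\,|\,a^{m_3}b,\quad\dots
$$

Suppose that the machine halts. The run then passes to the mirror stations, undoes the computation, and reaches $v_1$ carrying $m_0$. Continuing to $v_2$, we obtain a path $\gamma$ in $\G_0$ with $\mu(\gamma)=w\nu(\gamma)$. Let $\psi:\pi_1\G'\to\pi_1\G$ be the isomorphism that fixes $\pi_1\G_0$ and sends $e'$ to $e\gamma$. Let $\phi$ be the automorphism that sends $t$ to $t\mu(\gamma)$ and fixes the other letters. Then $\mu\psi=\phi\mu'$ and $\nu\psi=\phi\nu'$.

Suppose now that the machine does not halt. Then the run is infinite. If $\gamma_k$ denotes its first $k$ edges, then $w\nu(\gamma_k)$ is a prefix of the $\mu$-image of the run, and is strictly longer than $\mu(\gamma_k)$.

\smallskip\noindent\emph{Claim:} If $d$ is an immersed loop in $\G$, and $\mu(d)$ and $\nu(d)$ are commensurable, then $d$ lies in $\G_0$.
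\smallskip

Let $\ell$ be the bi-infinite path that repeats $d$. By hypothesis, $\mu(\ell)$ and $\nu(\ell)$ are the same reduced bi-infinite word, up to translation and inversion. We show by induction on $k$ that every occurrence of $e$ in $\ell$ is followed, in the direction of $e$, by $\gamma_k$. If this holds for $k$, then every occurrence of $t$ in the common word is followed by $w\nu(\gamma_k)$. This word includes the first letter of the $\mu$-image of the next edge of the run. As $\mu$ is an immersion, that edge is forced, which completes the induction. Thus an occurrence of $e$ could never be followed by another. Since $\ell$ is periodic, the Claim follows.

The Claim shows that $r(\mu,\nu)$ is computed entirely in $H_1(\G_0,\Z)$. The same classes count towards $r(\mu',\nu')$, and so does the independent class of $e'$. Hence $r(\mu,\nu)<r(\mu',\nu')$. Theorem \ref{t:C} now follows from Theorem \ref{t:morita}, by enumerating the machines and their initial configurations. \qed

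\subsection{An isomorphism invariant}

\begin{proposition}\label{p:invariant}
If $G_n(\mu,\nu)\cong G_n(\mu',\nu')$, then $r(\mu,\nu)=r(\mu',\nu')$.
\end{proposition}

\begin{proof}
The group $G=G_n(\mu,\nu)$ is a cycle of $2n+2$ direct products, whose edge groups are alternately diagonal and \emph{horizontal} (contained in the first factor). In $F\times F$, a conjugate of the diagonal meets $F\times1$ trivially, and two distinct cosets of the diagonal have cyclic common stabiliser. So if we collapse the horizontal edges of the Bass--Serre tree, we obtain a tree $\mathcal T$ in which any two edges have cyclic common stabiliser. The quotient of $\mathcal T$ is a cycle of length $n+1$, and each vertex group has the form
$$
V=(E\times E)\ast_{D\times1}(D\times D),
$$
where either $E=D$, or $E=F$ and $D$ is embedded by $\mu$ or $\nu$.

We first show that $\mathcal T$ is determined by $G$. Let $A\times B<G$, with $A$ and $B$ non-abelian free groups of finite rank. If an element of $A$ were hyperbolic, then $[B,B]$ would fix its axis pointwise, which is impossible. So $A$ is elliptic, and likewise $B$. Hence $A\times B$ fixes a vertex, which is unique because the edge groups are free.

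Now $V$ is generated by two such products. Each of them meets a third such product, $D\times(E\ast D)$, in a subgroup that is again of this form. An isomorphism between two of our groups therefore carries each vertex group into a vertex group. The same is true of its inverse, so it induces an equivariant bijection of vertices. Two vertices are adjacent exactly when their stabilisers have non-cyclic intersection. Thus we obtain an equivariant isomorphism of trees.

Consider pairs $(f,y)$, where $f$ is an edge of $\mathcal T$ and $y\neq1$ fixes $f$. Call $(f,y)$ and $(f',y')$ \emph{linked} if $f$ and $f'$ lie in different orbits and share a vertex whose stabiliser contains a non-trivial element commuting with both $y$ and $y'$.

Suppose that the shared vertex has stabiliser $V$, and that $y$ and $y'$ are $V$-conjugates of $(x,x)\in E\times E$ and $(d,d)\in D\times D$. In the Bass--Serre tree of the amalgam $V$, each of $y$ and $y'$ fixes a unique vertex, and these vertices differ. So an element commuting with both is conjugate into $D\times1$. Applying the first-coordinate retraction $V\to E$, we see that if the pairs are linked then $x$ and $d$ are commensurable in $E$. Conversely, if they are commensurable, then $(d,1)$ commutes with $(d,d)$ and with a conjugate of $(x,x)$.

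Call $(f,y)$ \emph{periodic} if a sequence of linked pairs, going once round the cycle, joins it to a translate of itself. For $n$ of the $n+1$ orbits of edges, the stabiliser of $f$ is a diagonal copy of $D$. For these, the preceding paragraph shows that $(f,(d,d))$ is periodic if and only if $\mu(d)$ and $\nu(d)$ are commensurable. So the periodic elements span a subgroup of rank $r(\mu,\nu)$ in the abelianised edge group. As $n\ge2$, these orbits are in the majority, and $r(\mu,\nu)$ is determined by $G$.
\end{proof}

\subsection{Proof of Theorem \ref{t:A}}
Take the immersions of Theorem \ref{t:C}. For each $i$, compute an integer $n\geq 2$ for which Theorem \ref{t:B} applies to both pairs. Put $G_i=G_n(\mu_i,\nu_i)$ and $G_i'=G_n(\mu_i',\nu_i')$, with their graph-of-groups presentations. If $i\in\mathcal H$, then $\phi\times\phi$ and $\psi\times\psi$ define an isomorphism of graphs of groups, so $G_i\cong G_i'$. If $i\notin\mathcal H$, then $G_i\not\cong G_i'$ by Proposition \ref{p:invariant}. \qed

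\section{Proof of Theorem \ref{t:B}}\label{s:B}

We shall apply Lemma \ref{l:criterion} to a tree of spaces. We first fix the paths to be used within a vertex space. We then give a local rule that decides where a path crosses each edge space, prove that this rule has a unique and stable solution, and insert pauses to make the paths fellow-travel synchronously.

Three small rational constants appear. The first two, $\eta$ and $\delta$, are absolute. The third, $\e$, is chosen last and depends on the group. Constants implicit in $O(\e)$ do not depend on $\e$. A quantity is \emph{bounded} if it has a bound that depends only on the group and on these three constants.

\subsection{Chambers and walls}
Realise each vertex group of the cycle of length $2n+2$ as the fundamental group of $X\times X$, where $X$ is $R$ or $\G$. Attach the edge spaces along the diagonal and by immersions into $X\times\{*\}$, where $*$ is a vertex. The result is a compact aspherical $2$-complex $Y$ with fundamental group $G=G_n(\mu,\nu)$.

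Give the edges of $R$ length $1$. In the $i$-th copy of $B(D)$, give each edge $e$ of $\G$ the length
$$
\ell_i(e)=\tfrac{n-i}{n-1}\,|\mu(e)|+\tfrac{i-1}{n-1}\,|\nu(e)|.
$$
All lengths are rational and at least $1$. We take $n_0\ge1/\eta$, so that $|\ell_{i+1}(e)-\ell_i(e)|\le\eta$.

The vertex spaces $T\times T$ of the universal cover $\widetilde Y$ will be called \emph{chambers}, and $d$ denotes the metric on the tree $T$. We give the first factor a second metric $d^*$. On the side of the $(i+1)$-st copy of $B(D)$ that faces the $i$-th, $d^*$ is obtained by rescaling the middle third of each edge so that the edge has length $\ell_i(e)$. In all other chambers $d^*=d$. Thus $d^*/d$ lies in $[1-3\eta,1+3\eta]$, and the metrics agree within distance $1/3$ of each vertex. For two points of a chamber, $d_1$, $d_1^*$ and $d_2$ denote the distances between their coordinates.

Each edge space of $\widetilde Y$ has the form $W\times[0,1]$. We call the tree $W$ a \emph{wall} and identify it with its images in the two adjacent chambers.
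\begin{itemize}
\item A \emph{diagonal} wall has the form $\{(x,gx)\mid x\in T\}$, with $g$ a deck transformation. It is measured by $d$ in either coordinate.
\item A \emph{horizontal} wall is a subtree of its \emph{carrier} $T\times\{y\}$, with $y$ a vertex. It is measured by $d^*$.
\end{itemize}
In both cases the two adjacent chambers give the wall the same metric. A diagonal wall is its own carrier.

\subsection{Paths within a chamber}
Consider the following list of speeds, in which a star means that the speed is measured with $d^*$:
\begin{equation}\label{e:speeds}
0<\tfrac15<\tfrac12<\tfrac23^*<\tfrac34<1<\tfrac43<2<3^*<5<7^*.
\end{equation}
As $\eta$ is small, these inequalities hold at every point of $T$.

A \emph{track} is a path in a chamber whose coordinates do not backtrack, and which consists of two legs, possibly degenerate. On each leg the second coordinate has unit speed and the first has a speed from the list. The two speeds must be neighbours in the list, and the one nearer to $1$ is used first. We also allow a leg of speed $7^*$ to be followed by a \emph{horizontal leg}, on which the first coordinate keeps that speed and the second is constant.

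\begin{lemma}\label{l:tracks}
There is a unique track from any point of a chamber to any other, and its duration is $\tau_0=\max\{d_2,\,d_1^*/7\}$. Subpaths of tracks are tracks. The position of a track at time $t$ is a Lipschitz function of its endpoints, uniformly in $t$.
\end{lemma}

\begin{proof}
Fix $d_2$. Move up the list, transferring time continuously from each speed to the next, and finally lengthen a horizontal leg. If $d_2>0$, the distance covered by the first coordinate increases strictly and continuously from $0$ to $\infty$. If $d_2=0$ there is only the horizontal leg. This gives existence and uniqueness.

Fix a pair of speeds, and let the first coordinate run from $x$ to $x'$. There are two candidates in $[x,x']$ for its position at time $t$: run forwards from $x$ at the first speed, or backwards from $x'$ at the second. The track takes the candidate further from $x$ if it accelerates, and the nearer one if it decelerates. In a tree, this is a Lipschitz function of the endpoints. The same is clear for the second coordinate, and for tracks with a horizontal leg. Finally, these finitely many descriptions apply on closed sets and agree where they overlap.
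\end{proof}

\subsection{Signals}
We work with four levels $k=0,1,2,3$, to which we attach the numbers
$$
\kappa_0=0,\qquad \kappa_1=\tfrac23,\qquad\kappa_2=3,\qquad\kappa_3=7 .
$$
By convention, $\kappa_{-1}=-\infty$ and $\kappa_4=\infty$.

Let $v$ be a point of a chamber, and let $p$ be an interior point of an oriented edge in the carrier of a wall of that chamber. Let $s_i=\pm d_i(p,v)$, with the positive sign if moving $p$ forwards decreases $d_i$. Define
$$
(\xi,h)=\begin{cases}(\pm d_1^*,\ d_2)&\text{on a horizontal wall, with the sign of $s_1$},\\[2pt]
\big(\tfrac12(s_1+s_2),\ \tfrac12|s_1-s_2|\big)&\text{on a diagonal wall.}\end{cases}
$$
So $\xi/h$ plays the role of the cotangent of the angle between the wall and the direction of $v$. The \emph{signal of level $k$} that $v$ sends to $p$ points forwards if $\xi>\kappa_kh$, points backwards if $\xi<-\kappa_kh$, and is absent otherwise.

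These signals point towards a bounded subtree $\Sigma_k(v)$ of the carrier. Indeed, let $v=(x,y)$. On a horizontal carrier, $\Sigma_k(v)$ is the ball of radius $\kappa_kd_2$ about $x$. On a diagonal wall, choose coordinates in which $g=1$. Then $\Sigma_0(v)$ is the midpoint of $[x,y]$, and $\Sigma_1(v)$ is the central two-thirds of $[x,y]$, while for $k=2,3$,
$$
\Sigma_k(v)=[x,y]\cup\{p\mid d_1+d_2\le\kappa_k|d_1-d_2|\}.
$$
In each case $\Sigma_k(v)$ is a Lipschitz function of $v$ for the Hausdorff metric.

Where a path crosses a wall will be decided by signals from the preceding and the following crossing points, according to this rule:
\begin{equation}\label{e:control}
\begin{array}{l|cc}
&\text{preceding point}&\text{following point}\\\hline
\text{horizontal wall}&\text{levels }1,3&\text{levels }0,2\\
\text{diagonal wall}&\text{levels }0,2&\text{levels }1,3
\end{array}
\end{equation}
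A \emph{passage} is an ordered pair of distinct walls of a chamber, thought of as entrance and exit. Each wall of a passage receives signals of two levels from the other wall. We call these its \emph{near} levels, and the remaining two its \emph{far} levels. Note that the near levels of the two walls have the same parity if and only if the walls are of different types.

From now on, $W$ and $W'$ denote the walls of a passage \emph{in either order}. A \emph{rectangle} is a product $e\times e'$ of edges of their carriers. In each rectangle, the \emph{threshold} of a near level $k$ of $W$ is the locus $\xi=\pm\kappa_kh$, across which the signal sent from $e'$ to $e$ changes. The thresholds of $W'$ lie in the same rectangles.

\subsection{Two adjustments}
Where two walls come together, their thresholds collide. This happens in only two situations, and we adjust the signals in both.

First, if two horizontal walls have the same carrier, we compute their signals with $h=1$ in place of $h=0$.

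Secondly, a horizontal carrier and a diagonal wall meet in a single vertex $o$. Identify both with $T$ by the first coordinate. To a pair of points near $o$, one on each, assign coordinates $\pm(a,b)$. Here $|a|$ and $|b|$ are the distances from $o$ of the horizontal and the diagonal point, and $a,b$ have the same sign when the points lie on the same edge of $T$. Then $d_1=|a-b|$ and $d_2=|b|$. Put
$$
L(a,b)=\sqrt{(a-b)^2+b^2},\qquad \Omega=\{L\le1/5\}.
$$
On $\Omega$ we have $|a|,|b|<1/3$. The thresholds there are the curves
$$
a-b=\pm\kappa_k|b|\quad\text{(horizontal wall)},\qquad 2b-a=\pm\kappa_k|a|\quad\text{(diagonal wall)}.
$$
Each curve is a pair of rays, and all of the rays that belong to one passage are distinct. On a curve of the first kind $\partial L/\partial a$ is constant, and on one of the second kind $\partial L/\partial b$ is constant. The gradient $\nabla L$ maps the set of rays bijectively to the boundary of an ellipse $\mathcal E$, and the outward normal at $\nabla L(z)$ has the direction of $z$.

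If a curve meets $\partial\Omega$ at $z$ and $z'$, we replace its part in $\Omega$ by the polygonal path
$$
z,\quad \delta\nabla L(z),\quad\delta\nabla L(z'),\quad z' .
$$
(This imitates Moreau's regularisation \cite{Moreau} of the convex function $L$.) The middle segment is a \emph{chord} of $\delta\mathcal E$. On it, $a$ is constant for a curve of the first kind, and $b$ is constant for one of the second kind.

For small $\delta$, the outer segments are pairwise disjoint, meet $\delta\mathcal E$ only at their ends, and are almost parallel to the rays that they replace. To see this, dilate by $1/\delta$. The segments then issue from distinct points of $\partial\mathcal E$, in directions that converge to the distinct outward normals.

We redefine the signals in $\Omega$ so that they change across the new curves. They still point towards a subtree. For the horizontal wall, the curves are disjoint graphs over the $b$-axis, and the family is symmetric in the origin. So one need only check that the right-hand curve of each level has $a\ge0$ when $b\ge0$. This holds because its chord has $a\geq0$ and its upper outer segment ends at a point with $a>0$, while its lower outer segment has $b<0$ at both ends. The same check applies to the diagonal wall, with $a$ and $b$ exchanged.

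Both adjustments are equivariant, and they move the subtrees $\Sigma_k$ by a bounded Hausdorff distance.

\subsection{The thresholds}
A piece of a threshold of $W$ in $e\times e'$ is \emph{idle} if the $e$-coordinate is constant on it. Signals on $e$ do not change along such a piece. The chords are idle. So is the threshold of level $0$ when both walls are diagonal and $e$ is perpendicular to $e'$ in the $(s_1,s_2)$-plane.

Once the idle pieces are removed, each threshold consists of at most four closed \emph{arcs} in each rectangle. Each arc is the graph of a strictly monotone function from part of $e'$ to $e$, and we write $\lambda$ for the absolute value of its slope. We write $\kappa'$ for the value along the arc of the ratio $|\xi|/h$ computed for $W'$. The \emph{successor level} of the arc is the far level $k'$ of $W'$ such that $\kappa_{k'-1}<\kappa'<\kappa_{k'+1}$.

If $e$ and $e'$ move $(s_1,s_2)$ in parallel directions, we call the arcs \emph{parallel}. In this case $h$ is constant, $\lambda=1$, $\kappa'=\kappa_k$ and $k'=k$.

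The other arcs are \emph{transverse}. To compute their data, we ignore for the moment the second adjustment and the difference between $d$ and $d^*$, and differentiate $\xi=\pm\kappa_k h$. For $W$ horizontal and $W'$ diagonal we obtain $\lambda=|1\pm\kappa_k|$ and $\kappa'=|1\mp\kappa_k|/|1\pm\kappa_k|$. For $W$ diagonal and $W'$ horizontal we obtain the same $\kappa'$ and half this $\lambda$. When both are diagonal we obtain $\lambda=\kappa_k$ and $\kappa'=1/\kappa_k$. Explicitly:
\begin{equation}\label{e:table}
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|ccccccc|ccc}
&\multicolumn{7}{c|}{W\text{ horizontal, }W'\text{ diagonal}}&\multicolumn{3}{c}{\text{both diagonal}}\\\hline
k&0&1&1&2&2&3&3&1&2&3\\
\kappa'&1&\frac15&5&\frac12&2&\frac34&\frac43&\frac32&\frac13&\frac17\\
k'&1&0&2&1&1&2&2&1&0&1\\
\lambda&1&\frac53&\frac13&4&2&8&6&\frac23&3&7
\end{array}
\end{equation}
Assign \emph{weights} to the levels by
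$$
(w_0,w_1,w_2,w_3)=\begin{cases}(11,20,50,500)&\text{on horizontal walls},\\(11,10,50,500)&\text{on diagonal walls}.\end{cases}
$$
We write $w_k$ for the weights on $W$ and $w'_k$ for those on $W'$. An actual arc inherits $\kappa'$ and $k'$ from the idealised arc that it replaces.

\begin{lemma}\label{l:arcs}
If $\eta$ and $\delta$ are small enough, there is $\rho>0$ such that, for every passage:
\begin{enumerate}
\item each arc is at distance at least $\rho$, in the product of the carriers, from the other arcs in its rectangle and from all thresholds of the other three near levels of the passage;
\item along an arc of $W$ in $e\times e'$, a signal of near level $l$ is present on $e'$ if and only if $\kappa'>\kappa_l$;
\item along each transverse arc of level $k$ we have $\lambda w'_{k'}\le\frac{12}{13}w_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Inside $\Omega$, item (1) holds by construction. Elsewhere $d_1+d_2$ is bounded away from $0$, provided we read $d_2$ as $1$ in the first adjustment. The thresholds of levels $0,1,2,3$ of a horizontal wall lie where $d_1^*/d_2$ equals $0,\frac23,3,7$ respectively. Those of a diagonal wall lie where $d_1/d_2$ or its reciprocal equals $1,5,2,\frac43$. These are the distinct entries of (\ref{e:speeds}). Arcs of the same level in one rectangle lie over distinct rays in the $(s_1,s_2)$-plane. This proves (1).

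Item (2) is true by definition for the idealised arcs. It persists because the perturbation is small outside $\Omega$, and no arc crosses a threshold of $W'$ inside $\Omega$. For (3), every entry of (\ref{e:table}) satisfies $\lambda w'_{k'}\le\frac{11}{12}w_k$, including the entries with the types exchanged and $\lambda$ halved. The true slopes converge to the tabulated ones as $\eta,\delta\to0$.
\end{proof}

\subsection{Rounding}
Choose an integer $Q$ such that $\frac1Q\Z$ contains all edge lengths in both metrics, the constant term in the equation of every parallel arc, and the value of $\tau_0$ along every parallel arc. This is possible because $h$ is constant along such an arc, with bounded denominator. The value of $\tau_0$ there is $d_2$, except in the first adjustment, where it is $\kappa_k/7$.

Choose $\e$ very small compared with $\rho$ and $1/Q$, and such that $w\e$ divides $1/Q$ for every weight $w$. Cut the edges of each wall and each carrier into \emph{links} of length $\e$, whose ends are \emph{nodes}. Cut them also, for each $k$, into \emph{cells of level $k$}, of length $w_k\e$. A parallel arc of level $k$ then carries cells of level $k$ exactly onto cells of level $k$.

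The \emph{arrow of level $k$} that $v$ sends to a link is the signal that it sends to the midpoint of the cell of level $k$ containing the link. If $k=0$ and there is no signal, we use instead a fixed $G$-invariant orientation of the edges. These are the arrows, in the sense of Section \ref{s:arrows}, of a bounded subtree $S_k(v)$ of the wall, and $S_0(v)$ is a node. The subtree $S_k(v)$ is within bounded distance of the projection of $\Sigma_k(v)$ to the wall.

A move between two nodes of a wall is a \emph{carry of level $k$} if it stays in one cell of level $k$, and the links that it crosses have an arrow of level $k-1$ (if $k>0$) but none of level $k+1$ (if $k<3$). The next lemma is the heart of the proof. It says that a carry provokes at most one carry on the next wall, and that this response is not felt on the wall where it originated.

\begin{lemma}\label{l:carry}
Let $W,W'$ be the walls of a passage, and fix subtrees for the far levels of $W$. Let $q'$ and $\hat q'$ be nodes of $W'$, and let $q$ and $\hat q$ be the sinks that they determine in $W$. Suppose that $q'\to\hat q'$ either crosses a single link, or is a carry of a far level with respect to the arrows sent by $q$. If $\hat q\neq q$, then:
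\begin{enumerate}
\item $q\to\hat q$ is a carry of some near level $k$, in a cell $I$;
\item an arc of level $k$ meets $\{\mathrm{mid}\,I\}\times[q',\hat q']$, and $[q',\hat q']$ lies in a cell of the successor level of this arc;
\item $q$ and $\hat q$ send the same arrows to every link that meets $[q',\hat q']$;
\item if $3$ is a near level of $W'$, then $q$ sends no arrow of level $3$ to $[q',\hat q']$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $e'$ be the edge containing $[q',\hat q']$. Each link of $[q,\hat q]$ has its orientation reversed, so one of its near arrows changes. Suppose that for the first link this happens at level $k$, and let $I$ be the corresponding cell. Then an arc of level $k$ meets $\{\mathrm{mid}\,I\}\times[q',\hat q']$. By Lemma \ref{l:arcs}(1), no threshold of the other three near levels passes within $\rho/2$ of $(q,q')$.

It follows that the arrows sent by $q$ to $[q',\hat q']$ are as described in Lemma \ref{l:arcs}(2). So if $q'\to\hat q'$ is a carry, its level is the successor level $k'$. A single link lies in a cell of every level. This proves (2). If $3$ is a near level of $W'$, then $\kappa'<7$, by (\ref{e:table}) for a transverse arc and by parity for a parallel one. This proves (4).

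We claim that $\hat q\in I$. If not, then $[q,\hat q]$ enters an adjacent cell $J$ of level $k$, and the arrow of level $k$ changes on $J$ too. Orient $I\cup J$ from $I$ to $J$, and order the possibilities as backward $<$ absent $<$ forward. The arrow increases on both cells. There are three cases.

Suppose first that the signed distances to points of $e'$ do not jump between $I$ and $J$. Then a single planar picture covers $(I\cup J)\times e'$. The separation argument of Lemma \ref{l:arcs}(1) applies in that picture, so both changes occur along one arc, prolonged if necessary into the next rectangle. If the arc is transverse, it maps $[q',\hat q']$ into an interval of length at most $\frac{12}{13}w_k\e$. If it is parallel, it maps $[q',\hat q']$ into one cell of level $k$. In neither case can the image contain both midpoints.

Otherwise, $I$ and $J$ meet at a vertex, and a coordinate of $e'$ lies in a third branch at that vertex. If the wall is horizontal, or if both coordinates lie in third branches, then the signals at the two midpoints are opposite at all times. So they cannot both increase. In $\Omega$ these two cases are exhaustive, according as the edge $e'$ is or is not one of the edges containing $I$ and $J$.

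In the remaining case the wall is diagonal and exactly one of $s_1,s_2$ changes sign between $I$ and $J$. But $s_1s_2$ is negative on every threshold of level $0$ or $1$, and positive on every threshold of level $2$ or $3$. This contradiction proves the claim. Item (3) follows, since $q$ moves by only $O(\e)$.

Finally, the links of $[q,\hat q]$ have no arrow of level $k+1$, since it would prevent their reversal. They always have an arrow of level $0$. Suppose that $k\ge2$. These links then have an unchanging arrow of level $k-2$, which agrees with the arrow of level $k$ whenever the latter is present. So they can be reversed only if they have an arrow of level $k-1$. This proves (1).
\end{proof}

\subsection{Timing}
A carry may be passed along arbitrarily many walls, changing $\tau_0$ slightly in each passage. We must prevent these changes from accumulating.

\begin{lemma}\label{l:time}
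If $\e$ is small enough, there is a $G$-invariant integer-valued function $\tau$ on pairs of nodes of the walls of a passage, with $\tau_0\le\tau\le\tau_0+2$, such that $\tau(q,q')=\tau(\hat q,\hat q')$ whenever $\hat q\ne q$ in Lemma \ref{l:carry}. The value $\tau(q,q')$ is determined by $\tau_0$, the cells and the arcs in an $O(\e)$-neighbourhood of $(q,q')$.
\end{lemma}

\begin{proof}
Consider a transverse arc of level $k$ in $e\times e'$. A \emph{box} of this arc is a product $I\times I'\subset e\times e'$ of closed cells, of levels $k$ and $k'$, such that the arc meets $\{\mathrm{mid}\,I\}\times I'$. We take the boxes of all transverse arcs of the passage, with $W$ and $W'$ in both roles. A \emph{cluster} is a component of their union, or a point outside it.

We claim that clusters have diameter $O(\e)$. By Lemma \ref{l:arcs}(3), an arc crosses successive midpoints at least $\frac{13}{12}w'_{k'}\e$ apart in $e'$. So a connected string of boxes of one arc involves at most $13$ midpoints. Maximal strings of different arcs can meet only on the boundaries of their rectangles, by Lemma \ref{l:arcs}(1). Each arc is monotone, so at most six of its boxes meet that boundary. The number of rectangles near any point is bounded independently of $\e$, and the claim follows.

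Let $\tau(q,q')$ be the maximum of $\lceil\tau_0+\frac1{2Q}\rceil$ over the cluster of $(q,q')$. If the arc in Lemma \ref{l:carry}(2) is transverse, then $(q,q')$ and $(\hat q,\hat q')$ lie in one box, and hence in one cluster. If it is parallel, then on both clusters $\tau_0$ is within $O(\e)$ of a single element of $\frac1Q\Z$, so $\lceil\tau_0+\frac1{2Q}\rceil$ is constant on their union.
\end{proof}

\subsection{Balanced sequences}
A \emph{chain} is the sequence of walls $W_1,\dots,W_m$ crossed by a geodesic in the tree dual to the walls. \emph{End data} for the chain consist of bounded subtrees for the two levels of $W_1$ that (\ref{e:control}) assigns to the preceding point, and for the two levels of $W_m$ that it assigns to the following point. These subtrees are nodes or unions of links, and a subtree of level $0$ must be a node.

A sequence of nodes $q_j\in W_j$ is \emph{balanced} if each $q_j$ is the sink for the arrows sent by $q_{j-1}$ and $q_{j+1}$, with the end data standing in for $q_0$ and $q_{m+1}$. Being the sink is a local condition: it involves only the links at $q_j$. Two sequences are \emph{$C$-close} if $d(q_j,\hat q_j)\le C$ for all $j$ and
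$$
\sum_{j=1}^{m-1}|\tau(q_j,q_{j+1})-\tau(\hat q_j,\hat q_{j+1})|\le C .
$$

\begin{proposition}\label{p:balanced}$\ $
\begin{enumerate}
\item Every chain with end data has a unique balanced sequence.
\item If the data at one end are moved by Hausdorff distance at most $c$, then the old and new balanced sequences are $C$-close, where $C$ depends on $c$ but not on the chain or the data.
\item Suppose that both subtrees in the data at $W_m$ are a node $v$. Then $(q_1,\dots,q_{m-1})$ is the balanced sequence of the shorter chain with data $S_k(v)$ at $W_{m-1}$. If level $3$ is among the data at $W_m$, then $q_m=v$. If not, $q_m$ is the projection of $v$ to the subtree of level $3$. The symmetric statement holds at $W_1$.
\end{enumerate}
\end{proposition}

\begin{proof}
We argue by induction on $m$. The case $m=1$ follows from (T1) and (T3), so let $m>1$. For each node $p\in W_m$, let $q_1(p),\dots,q_{m-1}(p)$ be the balanced sequence of the shorter chain with data $S_k(p)$.

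Move $p$ across a link to $\hat p$, and recompute the sinks in $W_{m-1},W_{m-2},\dots$ in turn, stopping when one of them does not move. By Lemma \ref{l:carry}(1), each move that occurs is a carry, so the lemma applies again in the next passage. By Lemma \ref{l:carry}(3), each recomputed node remains a sink after the next one has moved. The outcome is therefore balanced, and by uniqueness it is $(q_j(\hat p))$. With Lemma \ref{l:time}, this gives three facts.
\begin{enumerate}
\item[(a)] Each $q_j$ moves by at most $500\e$, and $\tau$ changes in at most one passage, by a bounded amount.
\item[(b)] The nodes $q_{m-1}(p)$ and $q_{m-1}(\hat p)$ send the same arrows to $[p,\hat p]$.
\item[(c)] If one of these arrows has level $3$, then $q_j(\hat p)=q_j(p)$ for all $j<m$.
\end{enumerate}

By (b), each link of $W_m$ has well-defined arrows of two levels. Together with the end data, they orient $W_m$. At a node $p$, this orientation agrees with the one defined by $q_{m-1}(p)$ and the end data. So at most one link leaves $p$, by (T1), and the balanced sequences correspond exactly to the sinks. By (T2) there is at most one.

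Consider the data in (3). If they include level $3$, every link points towards $v$. If not, a link can point away from $v$ only by virtue of an arrow of level $3$. By (c), the $q_j(p)$ are then constant along the directed path from $v$. This path therefore ends at the projection of $v$ to the fixed subtree $S_3(q_{m-1}(v))$. This proves (3), and existence for these data.

Now replace data that admit a sink $q_m$ by any others, at Hausdorff distance $c$ say. Every link on the new directed path from $q_m$ has been reversed. By (T3), this path has length at most $4c$, so it ends at a sink. This completes the proof of (1). Applying (a) to each link of the path gives (2). Lemma \ref{l:carry} treats the walls of a passage in either order, so the same arguments apply at $W_1$.
\end{proof}

\subsection{The paths fellow-travel}
Let $u$ and $v$ be vertices of chambers, and let $W_1,\dots,W_m$ be the walls that separate them. Take the unadjusted subtrees $S_k(u)$ and $S_k(v)$ as end data. Let $(q_j)$ be the balanced sequence, and put $q_0=u$ and $q_{m+1}=v$.

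The path $\sigma_{uv}$ follows the track from $q_j$ to $q_{j+1}$ in each chamber, and crosses the edge space at $q_j$ in unit time. After each track it pauses, so that the time spent in the chamber is $\tau(q_j,q_{j+1})$, or $\lceil\tau_0\rceil$ in the first and last chambers. These paths are equivariant.

It suffices to verify the inequality of Lemma \ref{l:criterion} when one endpoint moves along an edge of a chamber, or straight across an edge space. In the first case the end data move a bounded distance, so Proposition \ref{p:balanced}(2) and Lemma \ref{l:tracks} apply.

In the second case the chain gains a wall, on which the moving endpoint lies. The adjustments move subtrees by a bounded distance. So, by Proposition \ref{p:balanced}(2) and (3), the two sequences of crossing points on the old walls are $C$-close, with $C$ bounded. If the endpoint supplies level $3$ on the new wall, it is itself the new crossing point, and we are done. By (\ref{e:control}), two situations remain.

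Suppose that $v$ crosses a horizontal wall $W_m$. Let $z$ be the projection of $v$ to $\Sigma_3(q_{m-1})$. Since $\kappa_3=7$, the segment $[z,v]$ is the horizontal leg, possibly degenerate, of the track from $q_{m-1}$ to $v$. By Proposition \ref{p:balanced}(3), $q_m$ is within bounded distance of $[z,v]\cap W_m$. So, up to bounded error, the new path follows this track to $q_m$, crosses the wall, and completes the horizontal leg on the other side. It does so at the same speed, because the two metrics $d^*$ agree on $W_m$.

Suppose that $u$ crosses a diagonal wall $W_1$. Let $z$ be the projection of $u$ to $\Sigma_3(q_2)$. Along $[u,z]$ both coordinates approach those of $q_2$ at unit rate, and the ratio $d_1/d_2$ of the remaining distances lies in $[\frac34,\frac43]$. So $[u,z]$ is an initial part of the leg of speed $1$ on the track from $u$ to $q_2$. The node $q_1$ is within bounded distance of $z$. So, up to bounded error, the new path traverses $[u,z]$ on the other side of the wall at the same speed, crosses, and completes the track.

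In both situations the paths fellow-travel synchronously.

\subsection{The paths form a regular language}
Cut each track at integer times, and count its last fractional piece as one unit of time. All lengths and speeds are rational, and the endpoints of the tracks are nodes or vertices. By the description in the proof of Lemma \ref{l:tracks}, the cut points therefore lie in finitely many $G$-orbits. Thus each $\sigma_{uv}$ is a sequence of steps: pieces of tracks, crossings, and pauses. A piece of a track is itself a track, so it is determined by its endpoints.

A sequence of steps from $u$ to $v$ is $\sigma_{uv}$ if and only if:
\begin{enumerate}
\item in each chamber it consists of a track, cut as above, followed by pauses;
\item consecutive crossings are of distinct walls;
\item each crossing point is a sink for the arrows sent by its neighbours;
\item the number of pauses in each chamber is correct.
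\end{enumerate}
Sufficiency is the uniqueness statement in Proposition \ref{p:balanced}. We must check that a finite automaton can verify these conditions while reading the image of the path in $Y$.

Condition (1) constrains only consecutive steps and the number of changes of speed. For (2), a track joins a diagonal wall to itself exactly when its image in $X\times X$ stays in the diagonal. It joins a horizontal wall to itself exactly when it is horizontal and its image lifts, through the attaching immersion, to a path between the two given crossings. Both conditions are regular.

For (3) and (4), consider the quantities $d_1-c\,d_2$, where $c$ runs over the list (\ref{e:speeds}), with $d_1^*$ in place of $d_1$ when $c$ is starred. Distances here are measured from the start of the track. Each of these quantities is \emph{monotone along the track}, because the two speeds of a track are neighbours in the list. The same is true of $d_2$. The increments come from a finite set of rational numbers. So, for any fixed bound, an automaton can record each quantity exactly until it passes that bound, and record only its sign thereafter. It can also record $\tau_0$ mod $1$, and the initial and terminal portions, of any fixed length, of both coordinate paths.

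This information determines the signs of $s_1$ and $s_2$, the position of every threshold near the two ends of the track, and whether an adjustment applies. It therefore determines the arrows on the links at both ends. Comparing these for consecutive tracks verifies (3). By Lemma \ref{l:time}, the same information determines $\tau-\lceil\tau_0\rceil$, which is the required number of pauses. This verifies (4).

Lemma \ref{l:criterion} now shows that $G$ is biautomatic. This completes the proof of Theorem \ref{t:B}, and with it the proof of Theorem \ref{t:A}. \qed

\end{document}
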